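\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb,enumerate,hyperref}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bfL}{\mathbf{L}}
\newcommand{\cals}{\mathcal{S}}
\newcommand{\eub}[1]{\underline{E}#1}
\newcommand{\pt}{\{\bullet\}}
\newcommand{\VII}{(V$_{\mathrm{II}}$)}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\UNil}{UNil}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\lk}{lk}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{NRQ}{Nielsen Realization Question}
\newtheorem*{MMQ}{Manifold Model Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\makeatletter\let\c@equation=\c@theorem\makeatother
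\renewcommand{\theequation}{\thetheorem}

\title[Obstructions to Nielsen realization]{Obstructions to Nielsen realization and to manifold models for classifying spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Nielsen realization, classifying spaces for proper actions, manifold models, negative curvature}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a finite extension of the fundamental group $\pi$ of a closed aspherical manifold of dimension at least six. Suppose that $\pi$ is a Farrell-Jones group and that the non-trivial finite subgroups of $\Gamma$ have finite normalizers. We give necessary and sufficient conditions for the existence of a slice manifold model for $\eub{\Gamma}$, sharpening a theorem of Davis and L\"uck, and we show that the two conditions which remain for hyperbolic $\pi$ can both fail. We also prove that topological Nielsen realization fails for every non-trivial finite group, in every even dimension at least eight and every sufficiently large odd dimension, on closed Riemannian manifolds with curvature arbitrarily close to $-1$. This disproves a conjecture of L\"uck.
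\end{abstract}

\maketitle

\section{Introduction}

Throughout this paper we consider an extension
\begin{equation}\label{ext}
1\to\pi\to\Gamma\to G\to 1
\end{equation}
in which $G$ is finite and $\pi$ is the fundamental group of a closed aspherical topological manifold $M$ of dimension $d$. We write $\eub{\Gamma}$ for the classifying space for proper actions. Davis and L\"uck~\cite{DL} study two questions.

\begin{NRQ}
Is every monomorphism $G\to\Out(\pi)$ induced by a topological $G$-action on $M$?
\end{NRQ}

\begin{MMQ}
Does $\eub{\Gamma}$ have a cocompact manifold model?
\end{MMQ}

If $\pi$ has trivial center, then $G\to\Out(\pi)$ determines~\eqref{ext}, and a positive answer to either question gives a proper cocompact action of $\Gamma$ on a contractible manifold. Our counterexamples exclude every such action, however wild its fixed point sets may be.

Both answers are yes in constant negative curvature, by Kerckhoff~\cite{Ke} and Mostow rigidity. Negative answers for other manifolds are due to Raymond and Scott~\cite{RS}, Davis and Leary~\cite{DLe}, and Block and Weinberger~\cite{BW}. In variable negative curvature smooth realization can fail~\cite{FJ90}, but L\"uck conjectured that topological realization is possible whenever $\pi$ is hyperbolic~\cite[Conjecture~1.22]{Lu}. Hilman, Kirstein, and Kremer ask whether manifold models always exist for $G$ of odd order~\cite[Question~1.1]{HKK}.

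On the positive side, Davis and L\"uck construct manifold models with discrete singular set under a list of hypotheses~\cite[Theorem~1.16]{DL}. One of these, the homological condition (H), was removed for $G$ of prime order in~\cite{HKK}. Kremer~\cite{Kr1} proved L\"uck's conjecture for oriented $M$, $d\ge6$, and $G$ of odd prime order, provided that the homotopy fixed point set is equivalent to a PL manifold of dimension at most $(d-2)/2$. In~\cite{Kr2} he extended this to semifree homotopy actions of periodic groups of odd order.

We determine the obstructions when the singular set is discrete, and we disprove the conjecture for every non-trivial $G$.

\subsection{A special case}

We use the following conditions from~\cite{DL}.

\begin{definition}[Conditions on $\Gamma$]\
\begin{itemize}
\item[(F)] Non-trivial finite subgroups have finite normalizers;
\item[(M)] Each non-trivial finite subgroup lies in exactly one maximal finite subgroup;
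\item[(NM)] Non-trivial maximal finite subgroups are self-normalizing;
\item[\VII] Each virtually cyclic subgroup which maps onto $D_\infty$ lies in exactly one maximal subgroup of this kind.
\end{itemize}
\end{definition}

In the presence of (M), conditions (F) and (NM) are equivalent. If $\Gamma$ satisfies (F) and acts properly and cocompactly on a contractible manifold, then the singular set is discrete and (M) holds. For both facts see~\cite[Lemma~2.1]{DL}, which uses~\cite[Proposition~2.3]{CDK}.

A \emph{slice manifold model} is a $\Gamma$-manifold of the $\Gamma$-homotopy type of $\eub{\Gamma}$ which is obtained from a free proper cocompact $\Gamma$-manifold with spherical boundary components by coning off each sphere.

\begin{theorem}[Hyperbolic groups]\label{the:special}
Suppose that $\pi$ is hyperbolic, that $d\ge6$, and that $\Gamma$ satisfies (F). Then:
\begin{enumerate}
\item If $d\equiv3 \pmod 4$, there is a slice manifold model for $\eub{\Gamma}$;
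\item If $d\equiv0\pmod4$, or if $\Gamma$ has no element of order two, there is a slice manifold model if and only if (M) holds.
\end{enumerate}
\end{theorem}

\subsection{Main theorems}

Define $w\colon\Gamma\to\{\pm1\}$ by $H^d(\Gamma;\Z\Gamma)\cong\Z^w$. Let $H^\Gamma_*(-;\bfL)$ be the equivariant homology theory whose value on $\Gamma/H$ is $L^h_*(\Z H,w|_H)$, see~\cite[Section~3]{DL}.

\begin{theorem}[Existence]\label{the:existence}
Suppose that $d\ge6$, that $\pi$ is a Farrell-Jones group, and that $\Gamma$ satisfies (F). Then $\eub{\Gamma}$ has a slice manifold model if and only if the following conditions hold:
\begin{enumerate}[(a)]
\item The group $\Gamma$ satisfies (M);
\item There is a finite $\Gamma$-$CW$-model for $\eub{\Gamma}$;
\item The obstruction $\sigma(\Gamma)\in H_d^\Gamma(\eub{\Gamma}\to\pt;\bfL)$ of Section~\ref{sec:existence}, which is defined up to sign when (a) and (b) hold, is zero.
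\end{enumerate}
For odd $d$, condition (b) implies (a). Conditions (a) and (b) imply (c) if $\Gamma$ has no element of order two, and also if $\Gamma$ satisfies \VII\ and $d\equiv0,3\pmod4$.
\end{theorem}

If $\pi$ is hyperbolic or $\Gamma$ is a CAT(0)-group, then the Farrell-Jones Conjecture and (b) hold, and (F) implies \VII, see~\cite[Remark~1.19 and Lemma~2.1]{DL}. So Theorem~\ref{the:special} follows, as does its CAT(0) analogue.

Compared with~\cite[Theorem~1.16]{DL}, we assume neither condition (H), nor a condition on $w$, nor a slice system, and the vanishing of two $\UNil$-groups is replaced by the vanishing of one element. This settles the case $d\equiv3\pmod 4$, in which that theorem applies only to torsionfree $\Gamma$. The same restriction holds there for $d=5$, so our assumption $d\ge6$ loses no group with torsion.

The next theorem shows that neither (a) nor (c) can be omitted, and that the congruence condition on $d$ is optimal. Its second part realizes the possibility raised in~\cite[Subsection~10.2]{DL}.

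\begin{theorem}[Sharpness]\label{the:sharp}
Let $\epsilon>0$. In each of the following cases there is an extension~\eqref{ext} such that $M$ is Riemannian with sectional curvature in $[-1-\epsilon,-1]$, the map $G\to\Out(\pi)$ is injective, $\Gamma$ satisfies (F), and $\Gamma$ has no proper cocompact action on a contractible manifold:
\begin{enumerate}
\item\label{sharp:unil} $G$ is any group of even order, $d\ge6$ is any number with $d\equiv1,2\pmod4$, condition (M) holds, and $\sigma(\Gamma)\ne0$;
\item\label{sharp:M} $G$ is the non-abelian group of order $21$, $d=6$, and (M) fails.
\end{enumerate}
\end{theorem}

Without (F) there is a further obstruction, which exists at every prime: the fixed point sets of different elements may be linked at infinity.

\begin{theorem}[Non-realization]\label{the:nonrealization}
Let $G$ be a finite group, let $p$ be a prime dividing $|G|$, and let $\epsilon>0$. Suppose that one of the following conditions holds:
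\begin{itemize}
\item $d$ is even and $d\ge8$;
\item $d\ge2p+5$;
\item $p=2$ and $d\ge6$.
\end{itemize}
Then there are a closed Riemannian $d$-manifold $M$ with sectional curvature in $[-1-\epsilon,-1]$ and a monomorphism $G\to\Out(\pi_1M)$ such that:
\begin{enumerate}
\item The associated extension $\Gamma$ has no proper cocompact action on a contractible topological manifold;
\item The monomorphism is not induced by a topological $G$-action on any closed manifold homotopy equivalent to $M$.
\end{enumerate}
\end{theorem}

This disproves L\"uck's conjecture and answers the question of~\cite{HKK} in the negative. By Mostow rigidity one cannot take $\epsilon=0$. The examples also show that Kremer's bound $(d-2)/2$ cannot be raised to $d/2$, see Subsection~\ref{subsec:gap}.

Sections~\ref{sec:conditions} to~\ref{sec:existence} prove Theorem~\ref{the:existence}, following the strategy of~\cite{Lu,DL}. Section~\ref{sec:closing} reduces the construction of counterexamples to that of free actions on the boundaries of certain compact manifolds. These are built in Sections~\ref{sec:pseudofree} and~\ref{sec:linked}. Section~\ref{sec:comparisons} records the origin of the ideas and what remains open.

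\section{Relating some conditions on $\Gamma$}\label{sec:conditions}

Suppose that $d\ge6$, that $\Gamma$ satisfies (M) and (NM), and that $\eub{\Gamma}$ has a finite model. Let $\{F_i\mid i\in I\}$ represent the conjugacy classes of maximal finite subgroups, and put $\Sigma=\coprod_i\Gamma/F_i$. Every non-trivial finite subgroup fixes exactly one point of $\Sigma$. By~\cite[Theorem~1.12]{Lu} there is a finite $d$-dimensional model $E$ for $\eub{\Gamma}$ which contains $\Sigma$ in its zero-skeleton and is free outside $\Sigma$. (For torsionfree $\Gamma$, take any orbit of vertices.)

The finite free $\Z\Gamma$-complex $D_*=C_*(E,\Sigma)$ computes the homology and cohomology of the pair $(B\Gamma,\coprod_iBF_i)$, which we denote by $H_*(\Gamma,\Sigma;-)$ and $H^*(\Gamma,\Sigma;-)$. The long exact sequence of this pair with coefficients in $\Z\Gamma$ shows that the $w$-twisted dual complex has homology
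\begin{equation}\label{dual}
H_q(D^{d-*})\cong
\begin{cases}
\Z & q=0;\\
\Z[\Sigma]\otimes\Z^w & q=d-1;\\
0&\text{otherwise.}
\end{cases}
\end{equation}
Since $D_*$ is finite, free, and $d$-dimensional, we have
\[
H_d(\Gamma,\Sigma;\Z^w)=\hom_{\Z\Gamma}\bigl(H^d(\Gamma,\Sigma;\Z\Gamma),\Z^w\bigr)\cong\Z .
\]
Fix a generator $z$. Cap product with $z$ is a chain map $\zeta\colon D^{d-*}\to C_*(E\Gamma)$ which is bijective on $H_0$. Let $\kappa_i\in H_{d-1}(F_i;\Z^w)$ be the components of $\partial z$.

\begin{lemma}\label{lem:automatic}
Suppose that $F_i\ne\{1\}$. Then:
\begin{enumerate}
\item If $d$ is even, $w|_{F_i}$ is trivial and $F_i$ has $d$-periodic cohomology. If $d$ is odd, $F_i$ has order two and $w|_{F_i}$ is non-trivial;
\item The group $H_{d-1}(F_i;\Z^w)$ is cyclic of order $|F_i|$ and generated by $\kappa_i$. In other words, condition (H) of~\cite{DL} holds.
\end{enumerate}
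\end{lemma}

\begin{proof}
(1) Let $H\subseteq F_i$ be a non-trivial subgroup. It acts freely on $\Sigma$ outside one fixed point. As $D^{d-*}$ is a bounded complex of free $\Z H$-modules, its Tate hypercohomology vanishes. So~\eqref{dual} gives
\[
\Z/|H|=\widehat H^0(H;\Z)\cong\widehat H^d(H;\Z[\Sigma]\otimes\Z^w)=\widehat H^d(H;\Z^w).
\]
For cyclic $H$ the last group is zero if $d$ is even and $w|_H\ne1$, or if $d$ is odd and $w|_H=1$. It has order two if $d$ is odd and $w|_H\neq1$. Hence for even $d$ we get $w|_{F_i}=1$ and $\widehat H^d(F_i;\Z)\cong\Z/|F_i|$, which is equivalent to $d$-periodicity~\cite[VI.9.1]{Brown}. For odd $d$ every non-trivial element of $F_i$ has $w=-1$, so $|F_i|=2$.

(2) The first claim follows from (1). Put $A=\Z[\Gamma/F_i]$. The chain map $\zeta$ is $(d-1)$-connected by~\eqref{dual}, so
\[
z\cap-\colon H^1(\Gamma,\Sigma;A)\to H_{d-1}(\Gamma;A\otimes\Z^w)=H_{d-1}(F_i;\Z^w)
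\]
is onto. The module $A$ is finitely generated free over $\Z\pi$. Hence $H^q(\pi;A)=0$ for $q\le1$, and so $H^1(\Gamma;A)=0$. Therefore the coboundary $\bigoplus_jA^{F_j}\to H^1(\Gamma,\Sigma;A)$ is onto as well. Up to sign, the composite sends $a\in A^{F_j}$ to the image of $\kappa_j\cap a$. The group $A^{F_j}$ is spanned by the sums over free $F_j$-orbits and, if $j=i$, the trivial coset. The former contribute zero, since $H_{d-1}(F_j;\Z F_j)=0$. The latter contributes $\kappa_i$.
\end{proof}

In the next lemma we do not assume (M) or (NM).

\begin{lemma}\label{lem:odd}
If $d\ge7$ is odd, $\Gamma$ satisfies (F), and $\eub{\Gamma}$ has a finite model, then all finite subgroups of $\Gamma$ have order at most two. In particular (M) holds.
\end{lemma}

\begin{proof}
Let $H\subseteq\Gamma$ have prime order. The finite index subgroup $\pi H$ satisfies (M) and (F), so $w|_H\ne1$ by Lemma~\ref{lem:automatic}. Thus the kernel of $w$ is torsionfree.
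\end{proof}

\section{Poincar\'e complements}

We keep the assumptions made at the beginning of Section~\ref{sec:conditions}.

\begin{definition}
A \emph{Poincar\'e complement} for $(\Gamma,\Sigma)$ is a free $\Gamma$-$CW$-pair $(X,\partial X)$ such that:
\begin{itemize}
\item $\partial X=\coprod_i\Gamma\times_{F_i}S_i$, where $S_i\simeq S^{d-1}$;
\item The space $\widehat X$ obtained by coning off each component of $\partial X$ is contractible;
\item $(X/\Gamma,\partial X/\Gamma)$ is a finite $d$-dimensional Poincar\'e pair.
\end{itemize}
The same definition applies to $\pi$ and the free $\pi$-set $\Sigma$.
\end{definition}

The first two conditions imply that $\widehat X$ is a model for $\eub{\Gamma}$ and that $X$ is $(d-2)$-connected. They also imply that the only non-zero reduced homology group of $X$ is $H_{d-1}(X)\cong H_{d-1}(\partial X)$.

We recall the classification of Swan complexes, see~\cite[Remark~1.8]{DL}. For $F_i$ as in Lemma~\ref{lem:automatic}, each generator of $H_{d-1}(F_i;\Z^w)$ is the image of the fundamental class $[S_i/F_i]$ for some oriented, finitely dominated, free $F_i$-complex $S_i\simeq S^{d-1}$ of dimension $d-1$. This complex is unique up to $F_i$-homotopy equivalence of degree one.

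The next proposition is a variant of results in~\cite{Lu}. We prove it because we may not assume that the $S_i$ are finite.

\begin{proposition}\label{pro:complement}
Suppose that $\pi$ is a Farrell-Jones group. Then:
\begin{enumerate}
\item There is a Poincar\'e complement for $(\Gamma,\Sigma)$;
\item Any two are $\Gamma$-homotopy equivalent as pairs. The same holds for $(\pi,\Sigma)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By Lemma~\ref{lem:automatic} we can choose $S_i$ corresponding to $\kappa_i$. This defines $\partial X$. The projection $\partial X\to\Sigma$ is $(d-1)$-connected, and so is every cobase change of it. Hence the attaching maps of the cells of $(E,\Sigma)$ lift successively up to homotopy. We obtain a pair $(X,\partial X)$ with $\widehat X\simeq E$ and $C_*(X,\partial X)\cong D_*$.

The classes $\partial z$ and $\sum_i[S_i/F_i]$ in $H_{d-1}(\partial X/\Gamma;\Z^w)=\bigoplus_i\Z$ both map to $(\kappa_i)$. So their $i$-th components agree modulo $|F_i|$. Write $z=\sum_e m_ee$, where $e$ runs through the $d$-cells of $X/\Gamma$. The $m_e$ have greatest common divisor one, since $z$ generates the group of relative $d$-cycles. Adding the class of $S_i$ to the attaching map of $e$ changes $\partial z$ by $\pm m_e|F_i|\,[S_i/F_i]$ and keeps $\widehat X$ contractible. We can therefore arrange that $\partial z=\sum_i[S_i/F_i]$.

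Consider $z\cap-\colon H_q(D^{d-*})\to H_q(X)$. It is bijective for $q=0$ by the choice of $z$, and for $q=d-1$ by Poincar\'e duality in $\partial X/\Gamma$. Both sides vanish for all other $q$. So we have a finitely dominated Poincar\'e pair.

Both $C_*(X,\partial X)\cong D_*$ and $C_*(X)\simeq D^{d-*}$ have trivial finiteness obstruction. Hence the finiteness obstructions of the $S_i/F_i$ add up to zero in $\widetilde K_0(\Z\Gamma)$. The map $\bigoplus_i\widetilde K_0(\Z F_i)\to\widetilde K_0(\Z\Gamma)$ is bijective~\cite[Theorem~4.3]{DL}. So each $S_i$, and with it $X$, can be chosen finite.

(2) Let $X$ and $X'$ be Poincar\'e complements. Their relative chain complexes are canonically equivalent to $D_*$. So both have orientation character $w$, and we orient both by $z$. The boundary components then have the invariants $\kappa_i$, which gives a $\Gamma$-homotopy equivalence $\partial f\colon\partial X\to\partial X'$ of degree one on each component. Extend $\partial f$ to a map from the relative $(d-1)$-skeleton of $X$ to $X'$. Extend it further to $\widehat f\colon\widehat X\to\widehat X'$, using the cone of $\partial f$ on the cones.

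The obstruction to extending $\partial f$ to a $\Gamma$-map $X\to X'$ lies in
\[
H^d(X/\Gamma,\partial X/\Gamma;\pi_{d-1}X')\cong H_0\bigl(\Gamma;H_d(\widehat X',X')\otimes\Z^w\bigr)\cong\Z[\Sigma/\Gamma].
\]
The transfer embeds this group into $\Z[\Sigma/\pi]\cong H_d(\widehat X'/\pi,X'/\pi;\Z^w)$. Write the fundamental cycle of $\widehat X/\pi$ as the sum of its part in $X/\pi$ and the cones. Under $\widehat f$ the first part maps to the transferred obstruction, and the cones map to the image of $[\widehat X'/\pi]$. Since $\widehat f$ preserves $z$, it sends $[\widehat X/\pi]$ to $[\widehat X'/\pi]$. So the obstruction vanishes. The resulting map $X\to X'$ is bijective on $H_{d-1}$ and hence a $\Gamma$-homotopy equivalence. The proof for $(\pi,\Sigma)$ is the same, with all $F_i$ trivial.
\end{proof}

\section{Existence of manifold models}\label{sec:existence}

Let $(X,\partial X)$ be as in Proposition~\ref{pro:complement}. Write $\cals_n(\Gamma)$ and $\cals_n^{\per}(\Gamma)$ for the algebraic structure group of $(X/\Gamma,\partial X/\Gamma)$ and its periodic version, both with decoration $h$. We use the same notation for $\pi$. We need the following facts.

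\begin{itemize}
\item The total surgery obstruction $s(\Gamma)\in\cals_d(\Gamma)$ vanishes if and only if the pair is homotopy equivalent to a compact manifold with boundary. It is compatible with transfer. If there is a degree one normal map from a manifold to the pair, then $s(\Gamma)$ is, up to sign, the image of its surgery obstruction. See~\cite[Section~17 and pp.~207--208]{Ra} and~\cite[Section~6]{DL}.
\item Excision gives a natural isomorphism $\cals_n^{\per}(\Gamma)\cong H_n^\Gamma(\eub{\Gamma}\to\pt;\bfL)$, see the proof of~\cite[Theorem~7.2]{DL}.
\item If \VII\ holds, then by~\cite[Theorem~5.14]{DL} the inclusions induce an isomorphism
\begin{equation}\label{unil}
\bigoplus_{U}H_n^{U}(\eub{U}\to\pt;\bfL)\xrightarrow{\cong}H_n^\Gamma(\eub{\Gamma}\to\pt;\bfL),
\end{equation}
where $U$ runs through the conjugacy classes of maximal infinite dihedral subgroups.
\end{itemize}

By Lemma~\ref{lem:automatic} every involution has $w=(-1)^d$. So for $n=d$ each summand in~\eqref{unil} is $\UNil_d(\Z;\Z^{(-1)^d},\Z^{(-1)^d})$. This group is zero for $d\equiv0,3\pmod4$ and is not finitely generated for $d\equiv1,2\pmod4$, see~\cite[Remark~5.23]{DL}.

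\begin{definition}
Let $\sigma(\Gamma)\in H_d^\Gamma(\eub{\Gamma}\to\pt;\bfL)$ be the image of $s(\Gamma)$.
\end{definition}

By Proposition~\ref{pro:complement} this element depends only on $\Gamma$ and the sign of $z$.

\begin{proof}[Proof of Theorem~\ref{the:existence}]
A slice manifold model implies (a) and (b), see~\cite[Remark~1.20]{DL}. It also provides a Poincar\'e complement which is a manifold, so (c) holds.

Conversely, assume (a), (b), and (c). The cofiber of $\bfL\langle1\rangle\to\bfL$ has homotopy groups only in degrees $\le0$, and $L_0(\Z)=\Z$. Since $X$ has dimension $d$, we get an exact sequence
\[
\cals^{\per}_{d+1}(\Gamma)\to H_d(X/\Gamma,\partial X/\Gamma;\Z^w)\xrightarrow{\ j_\Gamma\ }\cals_d(\Gamma)\to\cals_d^{\per}(\Gamma).
\]
The transfer maps it to the corresponding sequence for $\pi$, as in the proof of~\cite[Theorem~8.1]{DL}. By (c) we have $s(\Gamma)=j_\Gamma(mz)$ for some $m\in\Z$. Hence $s(\pi)=j_\pi(m[X/\pi])$.

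Remove from $M$ one open disk for each point of $\Sigma/\pi$. The universal cover of the result is a Poincar\'e complement for $(\pi,\Sigma)$, so $s(\pi)=0$ by Proposition~\ref{pro:complement}~(2). Moreover $\cals^{\per}_{d+1}(\pi)=0$, because $\pi$ is a torsionfree Farrell-Jones group. Thus $j_\pi$ is injective, $m=0$, and $s(\Gamma)=0$.

So we may take $X$ to be a manifold. Its boundary components are homotopy spheres and hence spheres, and $\widehat X$ is a slice manifold model. The last two assertions follow from Lemma~\ref{lem:odd} and~\eqref{unil}. Note that \VII\ is vacuous if $\Gamma$ has no element of order two.
\end{proof}

\section{Closing up a block}\label{sec:closing}

\begin{definition}
Let $C$ be a finite group and let $0<\epsilon<1$. An \emph{$\epsilon$-block for $C$} is a compact connected smooth manifold $V$ of dimension $d\ge6$ with a free smooth $C$-action on $\partial V$ such that:
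\begin{itemize}
\item $\partial V$ is connected, and $\pi_1(\partial V)\to\pi_1(V)$ is an isomorphism of non-trivial groups;
\item The interior of $V$ has a metric $\rho^{-2}\overline g$ with sectional curvature in $(-1-\epsilon,-1+\epsilon)$. Here $\overline g$ is a smooth metric on $V$, and $\rho$ is a boundary defining function with $|d\rho|_{\overline g}=1$ on $\partial V$.
\end{itemize}
We put $\Gamma_V=\pi_1(\partial V/C)$.
\end{definition}

The action need not extend to $V$ and need not respect the metric. The second condition holds for the compactification of any convex cocompact hyperbolic manifold.

Let $R$ be a compact smooth manifold with a smooth triangulation. Cone off $\partial R$, subdivide each simplex into cubes in the standard way, and replace each cube by a Charney-Davis hyperbolization piece~\cite{CD}. Let $R^\circ$ be the result with the cone point removed.

\begin{theorem}[Ontaneda]\label{the:ontaneda}
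Suppose that the fundamental group of each component of $\partial R$ has trivial Whitehead group. Let $h$ be a Riemannian metric on $\partial R$, let $\epsilon>0$, and let $t_0\in\R$. For a suitable hyperbolization piece and some $t_1\ge t_0$, the manifold $R^\circ$ has a smooth structure and a Riemannian metric such that:
\begin{enumerate}
\item A neighborhood of its ends is $(-\infty,t_1+1)\times\partial R$ with the metric $dt^2+e^{2t}h$;
\item Outside $(-\infty,t_1)\times\partial R$ the sectional curvature lies in $(-1-\epsilon,-1+\epsilon)$.
\end{enumerate}
\end{theorem}

This is established in~\cite[Section~11]{On} in the course of proving Theorem~A of that paper. There the boundary is almost flat, but this is used only to get the vanishing of the Whitehead group and a cusp metric. See also~\cite[Theorem~1.1]{Be13}.

\begin{theorem}[Closing up]\label{the:closing}
Let $V$ be an $\epsilon$-block for a subgroup $C$ of a finite group $G$. Then there are a compact connected $d$-manifold $W$ and an epimorphism $\Gamma=\pi_1(W)\to G$ with kernel $\pi$ such that:
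\begin{enumerate}
\item\label{cl:boundary} $\partial W$ consists of two copies of $\partial V/C$. Their fundamental groups embed as subgroups $\Gamma_1,\Gamma_2\subseteq\Gamma$, on which the map to $G$ is the given map $\Gamma_V\to C$;
\item\label{cl:metric} Attaching a copy of $V$ to each boundary component of the $G$-cover of $W$ gives a closed manifold $M$ with fundamental group $\pi$. It is homotopy equivalent to a closed Riemannian manifold with sectional curvature in $(-1-\epsilon,-1+\epsilon)$;
\item\label{cl:malnormal} If $\gamma\Gamma_i\gamma^{-1}\cap\Gamma_j$ is infinite, then $i=j$ and $\gamma\in\Gamma_i$;
\item\label{cl:prime} Every subgroup of prime order is conjugate into $\Gamma_1$ or $\Gamma_2$. If it lies in $\Gamma_i$, then so does its normalizer;
\item\label{cl:out} The map $G\to\Out(\pi)$ is injective.
\end{enumerate}
\end{theorem}

\begin{proof}
Take the interior connected sum of $(\partial V/C)\times[0,1]$ with enough copies of $S^1\times S^{d-1}$ to extend $\Gamma_V\to C$ to an epimorphism onto $G$. Let $R$ be the associated connected $G$-cover, with a lifted smooth triangulation. The hyperbolization piece has the symmetries of the cube, so $G$ acts on $R^\circ$. The action is free, because $G$ freely permutes all cubes other than the cone point. Removing a small open ball about the cone point leaves a compact connected $G$-manifold $\overline W$ with boundary $\partial R$. Put $W=\overline W/G$. By van Kampen's theorem $\pi_1(M)=\pi_1(\overline W)=\pi$.

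Near infinity the metric of $V$ has the form $dt^2+e^{2t}h_{e^{-t}}$, where $h_u$ is a family of metrics on $\partial V$ which is smooth up to $u=0$~\cite[Lemma~5.2]{GL}. Let $\chi$ be a smooth cutoff function which is $1$ on $(-\infty,-1]$ and $0$ on $[0,\infty)$. Replace $h_{e^{-t}}$ by $h_{\chi(t-t_0)e^{-t}}$. The new curvature is $-1+O(e^{-t})$ uniformly in $t_0$, so it stays in $(-1-\epsilon,-1+\epsilon)$ if $t_0$ is large. For $t\ge t_0$ the metric is now $dt^2+e^{2t}h_0$, and the sublevel sets of $t$ are compact with convex boundary. In particular $V$ is aspherical and $\pi_1(V)$ is torsionfree hyperbolic, so its Whitehead group vanishes~\cite{BLR}.

Choose the hyperbolization piece by Theorem~\ref{the:ontaneda}, with $h_0$ on each boundary component. Cut $R^\circ$ along $t=t_1$ and glue in copies of $\{t\le t_1\}\subseteq V$. This gives a closed Riemannian manifold $M'$ with the required curvature. Both $M$ and $M'$ arise from $R^\circ$ by cutting off collars of the ends and attaching aspherical spaces along $\pi_1$-isomorphisms. So they are homotopy equivalent, compatibly with the subgroups carried by the ends. This proves~\eqref{cl:metric}.

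The copies of $V$ are locally convex in $M'$. Hence they are $\pi_1$-injective, which gives~\eqref{cl:boundary}, and their lifts to the universal cover are disjoint closed convex sets. If a non-trivial element of $\pi$ preserves such a set, its axis lies in that set. So it preserves at most one of them. This proves~\eqref{cl:malnormal}.

Cone off each boundary component of $\widetilde W$. The result is a finite-dimensional $\Gamma$-$CW$-complex homotopy equivalent to $\widetilde M$, hence contractible. The action is free outside the cone points, whose isotropy groups are the conjugates of $\Gamma_1$ and $\Gamma_2$. By Smith theory a subgroup of prime order fixes exactly one cone point. This proves~\eqref{cl:prime}.

The kernel in~\eqref{cl:out} is the image of the centralizer of $\pi$ in $\Gamma$. This centralizer is finite, since $\pi$ has trivial center. If it contained an element of prime order, then $\pi$ would lie in some $\Gamma_i$ by~\eqref{cl:prime}, contradicting~\eqref{cl:malnormal}.
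\end{proof}

All our blocks will exist for every $\epsilon$. After rescaling, the curvature bounds take the form stated in the introduction.

\section{Counterexamples satisfying (F)}\label{sec:pseudofree}

\subsection{Non-vanishing of $\sigma(\Gamma)$}

\begin{proof}[Proof of Theorem~\ref{the:sharp}~\eqref{sharp:unil}]
Let $V=S^1\times D^{d-1}$, the compactification of $\HH^d/\Z$. Divide $V$ by the involution $(u,x)\mapsto(\overline u,-x)$ and remove open cone neighborhoods of the two singular points. We get a cobordism $Z$ between two copies of $\R P^{d-1}$ and $Y_0=\R P^{d-1}\#\R P^{d-1}$. Its fundamental group is $D_\infty$, and each involution has orientation character $(-1)^d$.

The map
\[
L^h_d(\Z D_\infty,w)\to H_d^{D_\infty}(\eub{D_\infty}\to\pt;\bfL)
\]
has finitely generated cokernel, since $H_{d-1}^{D_\infty}(\eub{D_\infty};\bfL)$ is finitely generated. Its target is not finitely generated. As $L_d^h(\Z[\Z])$ is finitely generated, there is an element $\theta\in L^h_d(\Z D_\infty,w)$ which has non-zero image under this map and whose transfer to $L_d^h(\Z[\Z])$ is zero.

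By Wall realization~\cite{Wa} there is a smooth normal cobordism $T$ with obstruction $\theta$ from the identity of $Y_0$ to a homotopy equivalence $f\colon Y\to Y_0$. The corresponding double cover of $T$ has trivial obstruction. So the double cover of $Y$ is $h$-cobordant, and hence diffeomorphic, to $S^1\times S^{d-2}=\partial V$. Its deck transformation makes $V$ a block for $\Z/2$ with $\Gamma_V=D_\infty$.

Apply Theorem~\ref{the:closing}. By~\eqref{cl:prime}, every subgroup of prime order in $\Gamma$ has order two and is self-normalizing. Hence finite subgroups have exponent two, so they are abelian, and so they have order at most two. Thus (F), (M), and (NM) hold. By~\eqref{cl:malnormal}, $\Gamma_1$ and $\Gamma_2$ are non-conjugate maximal infinite dihedral subgroups.

Attach to each boundary component of $W$ the mapping cylinder of $f$ followed by $Z$. This gives a finite Poincar\'e pair. Its universal cover is a Poincar\'e complement, since $\widetilde Z$ with its boundary spheres coned off is the contractible space $\R\times D^{d-1}$. Replacing the two mapping cylinders by $T$ gives a normal map from a manifold to this pair. Its surgery obstruction is, up to signs, the sum of the images of $\theta$ under $\Gamma_1\to\Gamma$ and $\Gamma_2\to\Gamma$. Hence $\sigma(\Gamma)\ne0$ by~\eqref{unil}.

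Suppose that $\Gamma$ acts properly and cocompactly on a contractible manifold $N$. The singular set $N^{>1}$ is discrete, and each end of $(N\setminus N^{>1})/\Gamma$ has stable fundamental group $\Z/2$. A small closed manifold neighborhood of such an end is doubly covered by a compact manifold minus an interior point, so it is finitely dominated. Thus the ends are tame. Since $\widetilde K_0(\Z[\Z/2])=0$ and $d\ge6$, they have collars by Siebenmann's theorem~\cite{Si,KS}. This gives a Poincar\'e complement which is a manifold, contradicting $\sigma(\Gamma)\ne0$.
\end{proof}

\subsection{(F) does not imply (M)}

\begin{proof}[Proof of Theorem~\ref{the:sharp}~\eqref{sharp:M}]
Let $G=\Z/7\rtimes J$ be non-abelian with $|J|=3$. By Petrie~\cite{Pe}, $G$ acts freely and smoothly on a homotopy $5$-sphere $S$. Triangulate $S/J$ smoothly. Let $K_1,K_2\subseteq S$ be the preimages of the $2$-skeleton and of the dual $2$-skeleton. Then $S=U_1\cup_TU_2$, where $U_i$ is a $J$-invariant regular neighborhood of $K_i$ and $T$ is the common boundary. The spaces $U_1$, $U_2$, and $T$ are simply connected.

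We claim that there are $J$-diffeomorphisms $\phi_i$ of $S$ such that the seven $G$-translates of $\phi_i(U_i)$ are disjoint and $2$-cycles in different translates have linking number zero.

By general position, a $J$-isotopy makes the translates of $K_i$ disjoint. The group $G$ acts freely and transitively on the $21$ unordered pairs of translates. So it suffices to kill the form $\lambda(x,y)=\lk(x,ay)$ on $H_2(K_i)$ for one $a\in G\setminus J$. Given $2$-cells $e,e'$ of $K_i$, choose an arc from $e$ to $ae'$ which embeds in $S/G$ and otherwise misses all translates. Push a finger of $e$ along this arc and across $ae'$, and do so $J$-equivariantly. This is a $J$-isotopy of $K_i$, at the end of which the translates are disjoint again. Exactly one crossing occurs between $K_i$ and $aK_i$. So $\lambda$ changes by $\pm e^*\otimes e'^*$, where $e^*$ is the coordinate function of $e$, and either sign can be achieved. These forms generate all bilinear forms on $H_2(K_i)$, since it is a direct summand of $C_2(K_i)$. So we can make $\lambda$ zero. Shrinking $U_i$ towards $K_i$ proves the claim.

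Let $E_i$ be $S$ minus the interiors of the translates of $\phi_i(U_i)$. It is a simply connected free $G$-manifold, and $\phi_i$ identifies its boundary with $G\times_JT$. Put $Y=E_1\cup_{G\times_JT}E_2$. This is a closed orientable free $G$-manifold, $\pi_1(Y)$ is free of rank six, and $\pi_1(Y/G)=G*_JG$.

Next we show that $\widetilde Y$ is $3$-connected. We have $H_2(T)=A_1\oplus A_2$, where $A_i$ is the kernel of $H_2(T)\to H_2(U_i)$. By Alexander duality $H_3(E_i)=0$, and linking numbers identify $H_2(E_i)$ with a sum of copies of $H^2(U_i)$, one for each boundary component. Under the inclusion of a boundary component into $E_i$, the group $A_i$ maps isomorphically onto the corresponding summand, and $A_{3-i}$ maps to zero by the claim. Now $\widetilde Y$ is a tree of copies of $E_1$ and $E_2$ glued along copies of $T$. In its Mayer-Vietoris sequence the map $\bigoplus H_2(T)\to\bigoplus H_2(E_i)$ is therefore bijective. So $H_2(\widetilde Y)=H_3(\widetilde Y)=0$.

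An $n$-dimensional Poincar\'e complex with $(n-2)$-connected universal cover is determined by its fundamental group, its orientation character, and the image of its fundamental class in group homology, see~\cite{BBH}. Hence $Y\simeq Y_0=\#_6(S^1\times S^4)$. The smooth structure set of $Y_0$ is a point. Namely, $[Y_0,G/O]\cong H^4(Y_0;\Z)$ injects into $L_5(\Z[\pi_1Y_0])$ by the codimension one signatures, and $L_6(\Z[\pi_1Y_0])=L_6(\Z)$ acts trivially because there are no exotic $5$-spheres. So $Y$ is diffeomorphic to $Y_0$.

Thus the compactification $V$ of the quotient of $\HH^6$ by an orientation preserving Schottky group of rank six is a block for $G$ with $\Gamma_V=G*_JG$. Since $J$ is malnormal in $G$, a subgroup of prime order fixes only one vertex or one closed edge of the Bass-Serre tree. So it has finite normalizer in $\Gamma_V$. Apply Theorem~\ref{the:closing}. By~\eqref{cl:prime}, elements of prime order have finite centralizers in $\Gamma$, which implies (F). But $J$ lies in two finite subgroups which together generate an infinite group, so (M) fails. As recalled in the introduction, this excludes a proper cocompact action on a contractible manifold.
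\end{proof}

\section{Linked fixed point sets}\label{sec:linked}

In this section $C$ is cyclic of prime order $p$.

\subsection{The links}

\begin{definition}\label{def:link}
A \emph{$p$-essential link} is a disjoint union $L=L_0\amalg\dots\amalg L_n\subseteq S^{d-1}$, with $n\in\{1,2\}$, of smoothly embedded spheres $L_i\cong S^{k_i-1}$ with trivial normal bundles and codimensions $c_i=d-k_i$, such that:
\begin{enumerate}[(a)]
\item $3\le c_i\le k_i$. Moreover $c_i$ is even if $p$ is odd, and $c_i<k_i$ if $p=2$;
\item $L_1,\dots,L_n$ form a trivial link. So they bound standard disjoint disks $\Delta_i\subseteq D^d$, whose union $\Delta$ satisfies $D^d\setminus\Delta\simeq\bigvee_{i=1}^nS^{c_i-1}$;
\item The class of $L_0$ in $\pi_{k_0-1}(D^d\setminus\Delta)\otimes\Z_{(p)}$ is non-zero.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:links}
A $p$-essential link exists if $p=2$ and $d\ge7$. For odd $p$ it exists if $d\ge8$ is even or if $d\ge2p+5$.
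\end{lemma}

\begin{proof}
Suppose that $c_1\le c_0$, and let $\alpha\colon S^{k_0-1}\to S^{c_1-1}$ be smooth. Let $L_1$ be a standard sphere. Its complement is $\R^{k_1}\times S^{c_1-1}$. Let $L_0$ be the graph of $\alpha$ over $S^{k_0-1}\subseteq\R^{k_1}$. It represents $\alpha$. Its normal bundle is the sum of $\alpha^*TS^{c_1-1}$ and a trivial bundle of positive rank, hence trivial. We make the following choices.
\begin{itemize}
\item If $p=2$, take $c_0=c_1=\lfloor(d-1)/2\rfloor$. Let $\alpha$ be $\eta$ for odd $d$ and $\eta^2$ for even $d$.
\item If $p$ is odd and $d\equiv0\pmod4$, take $c_0=c_1=d/2$ and let $\alpha$ be the identity. This gives the Hopf link.
\item If $p$ and $d$ are odd, take even numbers $c_0,c_1\ge4$ with $c_0+c_1=d-2p+3$ and $c_0-c_1\in\{0,2\}$. Let $\alpha$ be Serre's element of order $p$ in the $(2p-3)$-stem of $S^{c_1-1}$.
\end{itemize}
It remains to treat odd $p$ and $d\equiv2\pmod4$ with $d\ge10$. Take $c_0=4$ and $c_1=c_2=d/2-1$. In $\R^{d-1}=\prod_{i=0}^2\R^{c_i-1}$ consider the Borromean link
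\[
L_i=\{x_i=0,\ |x_{i+1}|^2+|x_{i+2}|^2/4=1\},\qquad i\in\Z/3 .
\]
Any two components form a trivial link, and the third represents, up to sign, the Whitehead product of their meridians~\cite{Ha}. This product has infinite order.
\end{proof}

\subsection{Permuting fibers by a free action}

Let $C$ act on $\R^c$ by $-1$ if $p=2$, and by complex $p$-th roots of unity if $p$ is odd and $c$ is even. The resulting free action on a product $B\times S^{c-1}$ preserves every fiber. The next lemma conjugates it so that it permutes $p$ given fibers.

\begin{lemma}\label{lem:permute}
Let $(c,k)$ satisfy Definition~\ref{def:link}~(a). Let $B$ be a connected oriented smooth $k$-manifold, and let $\beta_g\colon D^k\to B$, $g\in C$, be disjoint orientation preserving embeddings. Define $e_g\colon D^k\times S^{c-1}\to B\times S^{c-1}$ by $e_g(x,v)=(\beta_g(x),gv)$. Then there is a $C$-action on $B\times S^{c-1}$, smoothly conjugate to the standard one, such that $h\circ e_g=e_{hg}$ for all $g,h\in C$.
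\end{lemma}

\begin{proof}
Let $Q$ be the configuration space of injective maps $\xi\colon C\to\R^k$, with the action $(h\xi)(g)=\xi(h^{-1}g)$. It is $(k-2)$-connected. The group $\pi_{k-1}(Q)=H_{k-1}(Q)$ has a basis indexed by the two-element subsets of $C$, which $C$ permutes up to sign. Equivariant maps $S^{c-1}\to Q$ have the form $v\mapsto(f(g^{-1}v))_{g\in C}$ for a map $f\colon S^{c-1}\to\R^k$. The inclusion $S^{c-1}\subseteq\R^k$ gives one such map.

We claim that there is one which is non-equivariantly nullhomotopic. This is clear for $c<k$. If $c=k$, then $p$ is odd. So $C$ acts freely on its two-element subsets, and $\pi_{k-1}(Q)$ is a free $\Z C$-module. The class of an equivariant map is invariant, as $C$ preserves the orientation of $S^{k-1}$. It is therefore a norm $\sum_g gy$. Changing the map equivariantly by $-y$ on a free orbit of small disks makes it nullhomotopic.

Choose a smooth $f$ as in the claim. For small $\delta>0$ the embeddings
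\[
e'_g(x,v)=(f(v)+\delta x,\,gv)
\]
into $\R^k\times S^{c-1}$ are disjoint, and they satisfy $h\circ e'_g=e'_{hg}$ for the standard action. Regard $\R^k$ as an oriented chart of $B$. Over $u\in S^{c-1}$ the images are the disks of radius $\delta$ about the points $f(g^{-1}u)$. For small $\delta$, a nullhomotopy moves these disks disjointly to positions independent of $u$. The disk theorem then moves them to the $\beta_g$. Hence $\coprod_g e'_g$ is isotopic to $\coprod_g e_g$. Isotopy extension gives a diffeomorphism $\Phi$ with $\Phi\circ e'_g=e_g$ for all $g$. Conjugate the standard action by $\Phi$.
\end{proof}

\subsection{The block associated to a link}\label{subsec:block}

Fix a $p$-essential link $L$ and $0<\epsilon<1$. For each $i$ use coordinates $(x,y)\in\R^{k_i}\times\R^{c_i}$ on the closed Poincar\'e ball $\overline{\HH}{}^d$. Identify disjoint closed tubular neighborhoods $T_i$ of the $L_i$ with the sets $\{|x|\ge|y|\}$ in the round sphere $S^{d-1}$. Choose a metric $g_L$ on $S^{d-1}$ for which these identifications extend to isometries of slightly larger neighborhoods. Let $E_L$ be the complement of the interiors of the $T_i$.

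We use the warping trick of Farrell and Jones~\cite{FJ89}. For large $r\ge1$, the cone metric $dt^2+\sinh^2(t)g_L$ on $\R^d\setminus\{0\}$ can be changed inside the ball of radius $r$ to a smooth metric on $\R^d$ with curvature in $(-1-\epsilon,-1+\epsilon)$. This is done by slowly deforming $g_L$ to the round metric. Fix such an $r$.

By residual finiteness there is a closed oriented hyperbolic manifold $B_i=\HH^{k_i}/\Lambda_i$ with disjoint orientation preserving isometric embeddings $\beta_{i,g}$, $g\in C$, of the closed ball of radius $2r$. Let $\Lambda_i$ act on $\HH^d$, preserving $\HH^{k_i}=\{y=0\}$ and acting trivially in the normal directions. The compactification of $\HH^d/\Lambda_i$ is a disk bundle $X_i$ over $B_i$ with boundary $B_i\times S^{c_i-1}$. Extend $\beta_{i,g}$ to an isometric chart $\psi_{i,g}$ of the part of $X_i$ over its image, using the map $g\in O(c_i)$ in the normal directions. On the boundary this chart is the embedding $e_g$ of Lemma~\ref{lem:permute}.

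The sector $\{|x|\le|y|\}\subseteq\overline{\HH}{}^d$ projects onto the ball of radius $\operatorname{artanh}(1/\sqrt2)<1$ in $\HH^{k_i}$. So we can define
\[
X_i'=X_i\setminus\bigcup_{g\in C}\psi_{i,g}\{|x|<|y|\}.
\]
This space contains $B_i$ as a deformation retract. Take one copy of the compactified cone over $(E_L,g_L)$ for each $g\in C$. Glue its face over $\partial T_i$ to $X_i'$ by means of $\psi_{i,g}$. Call the result $V$.

The metrics fit together smoothly away from the $p$ cone points. The ball of radius $r$ about each cone point is the corresponding ball in the cone over $(S^{d-1},g_L)$, and there we apply the warping trick. In the coordinate $s=\tanh(t/2)$ the cone metric is $4(1-s^2)^{-2}(ds^2+s^2g_L)$. So $V$ is a compact smooth manifold which satisfies the metric condition for an $\epsilon$-block.

The boundary $\partial V$ is the union of the $p$ copies of $E_L$ and of the manifolds $B_i\times S^{c_i-1}$ with neighborhoods of $p$ fibers removed. Let $C$ permute the copies of $E_L$ and act on the other pieces by Lemma~\ref{lem:permute}. These actions fit together to a free smooth action. Since $k_i\ge c_i\ge3$, the space $E_L$ and the gluing loci $S^{k_i-1}\times S^{c_i-1}$ are simply connected, and removing the fibers does not change fundamental groups. By van Kampen's theorem, $\pi_1(\partial V)\to\pi_1(V)$ is bijective and
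\begin{equation}\label{freeproduct}
\Gamma_V=(\Lambda_0\times C)*\dots*(\Lambda_n\times C).
\end{equation}
So $V$ is an $\epsilon$-block for $C$. Let $a_i$ generate the factor $C$ in $\Lambda_i\times C$.

The universal cover $\widetilde V$ is a tree of cones and universal covers of the $X_i'$. Let $o\in\widetilde V$ be the vertex of the cone which contains the base point used in~\eqref{freeproduct}. The lifts $\widetilde B_i\cong\R^{k_i}$ through $o$ are $\Lambda_i$-invariant. They meet one another only in $o$, and near $o$ their union is the cone over $L$.

\subsection{The obstruction}

In an action of $\Gamma_V$, the fixed point sets of the $a_i$ would be disjoint substitutes for the planes $\widetilde B_i$. Smith theory controls only their mod $p$ cohomology, so we test them with $p$-finite spaces. From now on cohomology is \v Cech cohomology, and coefficients are in $\F_p$ unless stated otherwise.

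We call a simply connected $CW$-complex $K$ \emph{$p$-finite of height $m$} if its homotopy groups are finite $p$-groups which vanish above degree $m$.

\begin{lemma}\label{lem:pfinite}\
\begin{enumerate}
\item Let $S$ be a simply connected finite complex, and let $\alpha\in\pi_m(S)$ be non-zero in $\pi_m(S)\otimes\Z_{(p)}$. Then $\alpha$ has non-zero image under some map from $S$ to a $p$-finite complex of height $m$;
\item Let $K$ be $p$-finite of height $m$, and let $(Y_s)\to(Y'_s)$ be a map of inverse sequences of metrizable spaces. Suppose that $\colim_sH^q(Y'_s)\to\colim_sH^q(Y_s)$ is bijective for $q\le m$ and injective for $q=m+1$. Then $\colim_s[Y'_s,K]\to\colim_s[Y_s,K]$ is bijective.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The $p$-profinite completion of $S$ has the $p$-completion of $\pi_m(S)$ as its $m$-th homotopy group~\cite[Section~6]{AM}. So $\alpha$ is detected in some complex whose homotopy groups are finite $p$-groups. Pass to its universal cover and $m$-th Postnikov stage.

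(2) Consider the induced map between the colimits of the simplicial mapping spaces with target $K$. Eilenberg-MacLane spaces represent \v Cech cohomology on metrizable spaces. So this map is a weak equivalence for the target $K(\F_p,q)$ with $q\le m$, and an inclusion of components for $q=m+1$. The complex $K$ is built from a point by finitely many homotopy fibers of maps to $K(\F_p,q)$ with $q\le m+1$. Filtered colimits preserve homotopy fibers, so the claim follows by induction.
\end{proof}

\begin{proposition}\label{pro:obstruction}
Let $\Gamma$ be obtained from the block of Subsection~\ref{subsec:block} by Theorem~\ref{the:closing}. Then $\Gamma$ has no proper cocompact action on a contractible manifold.
\end{proposition}

\begin{proof}
Identify $\Gamma_V$ with $\Gamma_1$, and $\widetilde V$ with the corresponding subspace of $\widetilde M$.

\emph{Step 1: A map which detects the link.} Take a small ball $D$ about $o$. For $i\ge1$, replace the cone $\widetilde B_i\cap D$ by the disk $\Delta_i$. This gives disjoint closed subsets of $\widetilde M$ homeomorphic to $\R^{k_i}$. Let $P$ be their union. By Alexander duality, $D\setminus\Delta\to\widetilde M\setminus P$ is a homology isomorphism. Put $m=k_0-1\le d-4$. Lemma~\ref{lem:pfinite} gives a $p$-finite complex $K$ of height $m$ and a map
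\[
\phi\colon\widetilde M\setminus P\to K
\]
whose restriction to $L_0=\widetilde B_0\cap\partial D$ is not nullhomotopic. The complement of the interior of $D$ in $\widetilde B_0$ is $L_0\times[0,\infty)$ and misses $P$. Hence
\begin{equation}\label{essential}
\text{$\phi$ is not nullhomotopic on any neighborhood of infinity in $\widetilde B_0$.}
\end{equation}

\emph{Step 2: The fixed point sets.} Suppose that $\Gamma$ acts properly and cocompactly on a contractible manifold $N$. Then $N$ has dimension $d$, and there is a proper $\pi$-homotopy equivalence $f\colon N\to\widetilde M$. Let $A_i$ be the fixed point set of $a_i$. For $i\ne j$ the elements $a_i$ and $a_j$ generate an infinite group, so the $A_i$ are pairwise disjoint.

The centralizer of $a_i$ acts cocompactly on $A_i$, because only finitely many conjugates of $a_i$ have a fixed point in a given compact set. This centralizer is $\Lambda_i\times C$, by Theorem~\ref{the:closing}~\eqref{cl:prime} and~\eqref{freeproduct}. So $A_i/\Lambda_i$ is compact.

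By Smith theory~\cite[Chapter~III]{Bredon}, $A_i$ is non-empty and acyclic over every field of characteristic $p$. In particular it is acyclic with coefficients in the abelian group $\F_p\Lambda_i\cong\overline{\F}_p$. The Cartan-Leray spectral sequence gives natural isomorphisms
\[
H^*_c(A_i)\cong H^*(A_i/\Lambda_i;\F_p\Lambda_i)\cong H^*(\Lambda_i;\F_p\Lambda_i),
\]
and the same holds for $\widetilde B_i$. Choose a $\Lambda_i$-homotopy equivalence $r_i\colon N\to\widetilde B_i$. We conclude that
\begin{equation}\label{smith}
\text{$r_i\colon A_i\to\widetilde B_i$ is proper and induces isomorphisms on $H^*$ and $H^*_c$.}
\end{equation}

\emph{Step 3: Extension to the complement of $A=A_1\cup\dots\cup A_n$.} Exhaust $N$ by compact sets $N_s$. Put $Z_{i,s}=\Lambda_iN_s$ and $Z_s=Z_{1,s}\cup\dots\cup Z_{n,s}$. We consider only $s$ so large that $A_i\subseteq Z_{i,s}$ for all $i$ and $f^{-1}(P)\subseteq Z_s$. For $i\ne j$ the set $Z_{i,s}\cap Z_{j,s}$ is compact, since the action is proper and $\Lambda_i\cap\Lambda_j=\{1\}$.

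Choose a $\Lambda_i$-homotopy inverse $r_i'$ of $r_i$. A $\Lambda_i$-homotopy from the identity to $r_i'r_i$ restricts to a proper homotopy of $Z_{i,s}$ inside some $Z_{i,s'}$. So $r_i^*$ identifies the pro-group $(H_c^*(Z_{i,s}))_s$ with $H^*_c(\widetilde B_i)$. By~\eqref{smith}, restriction to $H^*_c(A_i)$ is a pro-isomorphism. If $n=2$, the compact sets $Z_{1,s}\cap Z_{2,s}$ exhaust the contractible space $N$, so their cohomology is pro-trivial in positive degrees. By Mayer-Vietoris, $(H^q_c(Z_s))_s\to H^q_c(A)$ is a pro-isomorphism for $q\ge2$. Hence $(H_c^q(Z_s,A))_s$ is pro-trivial for $q\ge3$.

Alexander duality gives $H_q(N\setminus A,N\setminus Z_s)\cong H_c^{d-q}(Z_s,A)$. Therefore
\[
\colim_sH^q(N\setminus A,N\setminus Z_s)=0\qquad\text{for }q\le d-3 .
\]
Since $m+1\le d-3$, Lemma~\ref{lem:pfinite}~(2) gives a map $\phi'\colon N\setminus A\to K$ which is homotopic to $\phi\circ f$ on $N\setminus Z_s$ for some $s$.

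\emph{Step 4: The contradiction.} The set $A_0$ lies in $N\setminus A$ and is acyclic. So $\phi'|_{A_0}$ is nullhomotopic, by Lemma~\ref{lem:pfinite}~(2) applied to $A_0\to\pt$. As $A_0\cap Z_s$ is compact, $\phi\circ f$ is nullhomotopic on a neighborhood of infinity in $A_0$.

The maps $f,r_0\colon N\to\widetilde M$ are $\Lambda_0$-homotopic. On $A_0$ the homotopy is proper and has $\Lambda_0$-cocompact image, and this image meets $P$ in a compact set. So $\phi\circ r_0$ is also nullhomotopic on a neighborhood of infinity in $A_0$.

Let $O_s\subseteq\widetilde B_0$ be the complements of an exhaustion by closed balls. By~\eqref{smith} and the Five-Lemma, $\colim_sH^*(O_s)\to\colim_sH^*(A_0\cap r_0^{-1}O_s)$ is bijective. Lemma~\ref{lem:pfinite}~(2) now shows that $\phi$ is nullhomotopic on some $O_s$. This contradicts~\eqref{essential}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:nonrealization}]
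For $p=2$ and $d=6$, assertion (1) is contained in Theorem~\ref{the:sharp}~\eqref{sharp:unil}. In all other cases choose a subgroup $C\subseteq G$ of order $p$, and combine Lemma~\ref{lem:links}, Theorem~\ref{the:closing}, and Proposition~\ref{pro:obstruction}.

For (2), suppose that such a $G$-action exists. Its lifts to the universal cover form an extension of $\pi$ by $G$ with the same outer action as $\Gamma$. Since $\pi$ has trivial center, this extension is isomorphic to $\Gamma$, which contradicts (1).
\end{proof}

\section{Comparisons}\label{sec:comparisons}

\subsection{The gap hypothesis}\label{subsec:gap}

Let $G$ have odd prime order, let $d\ge8$ be divisible by four, and use the Hopf link. Then $V$, and hence $M$, is orientable. The homotopy fixed point set of $M$ is the disjoint union of the spaces $B(N_\Gamma H/H)$, where $H$ runs through the conjugacy classes of non-trivial finite subgroups~\cite{Kr1}. By Theorem~\ref{the:closing}~\eqref{cl:prime} and~\eqref{freeproduct}, each of these is a closed hyperbolic manifold of dimension $d/2$. So~\cite[Theorem~B]{Kr1} becomes false if its bound $(d-2)/2$ is replaced by $d/2$.

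\subsection{Sources of the constructions}

Lemma~\ref{lem:automatic}~(2) extends a result of~\cite{HKK}. Equivariant Poincar\'e duality, from which it is derived there, has since been established for arbitrary $G$ in~\cite[Theorem~1.2]{Kr2}. Our proof is a direct one in group cohomology. The transfer argument of Section~\ref{sec:existence} refines that of~\cite{DL}.

The manifolds $Y$ in the proof of Theorem~\ref{the:sharp}~\eqref{sharp:unil} are of the kind found by Cappell~\cite{Ca}. The idea of combining them with relative hyperbolization is due to Block and Weinberger~\cite{BW}; we add negative curvature and the exact range of dimensions. The amalgam in Theorem~\ref{the:sharp}~\eqref{sharp:M} was suggested by Hillman's Poincar\'e $3$-complex with fundamental group $S_3*_{\Z/2}S_3$~\cite{Hi}. Hyperbolic plumbing goes back to Gromov, Lawson, and Thurston~\cite{GLT}. Nguyen Phan~\cite{NP} used Ontaneda's construction to close up pieces other than cusps.

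If one asks only for hyperbolic $\pi$, then Theorem~\ref{the:ontaneda} can be replaced by relative strict hyperbolization~\cite{CD,DJW,Be07}. In that construction $M$ is aspherical and $\pi$ is hyperbolic relative to the copies of $\pi_1(V)$. Hyperbolicity of $\pi$ and Theorem~\ref{the:closing}~\eqref{cl:malnormal} then follow from~\cite{Os}.

\subsection{Remaining cases}

We obtain no counterexamples in dimensions four and five. For a general group of odd order with smallest prime divisor $p$, Theorem~\ref{the:nonrealization} also leaves open $d=6$ and odd $d<2p+5$. In Theorem~\ref{the:existence} the criterion does not use \VII, but we have not computed the obstruction group when \VII\ fails.

\end{document}
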